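\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\la}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\bP}{\mathbf P}
\newcommand{\bR}{\mathbf R}
\newcommand{\be}{\mathbf e}
\newcommand{\fb}{\mathfrak b}
\numberwithin{equation}{section}

\title[Macroscopic bounds for very soft potentials]{The sharp range of macroscopic $L^\infty$ bounds for the homogeneous Boltzmann equation with very soft potentials}
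\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the spatially homogeneous Boltzmann equation in $\R^3$ without angular cutoff, for very soft potentials $-3<\gamma<-2s$ with $1/2\le s<1$. The angular kernel is assumed to satisfy the criterion of Imbert, Silvestre and Villani with strict inequality. We prove that smooth solutions are bounded in $L^\infty(\R^3)$ at positive times in terms of their mass, energy and entropy alone when
\[
 \gamma+4s>\min\bigl\{\tfrac43s,\ 2\sqrt{s(1-s)}\bigr\},
\]
and that no such bound exists when the inequality is reversed. The exponents of every very soft inverse power law, for which $\gamma+4s=1$, lie in the first range. The proof of the bound has two parts. We first show that the Fisher information with weight $\la v^{-2}$ is generated from the macroscopic bounds. We then run a De Giorgi iteration on a localized truncated entropy. At large velocities the iteration closes through a Faber--Krahn inequality that combines collisions against the bulk of the gas with collisions inside an upper level set. The counterexamples are thin packets of fast particles that carry a bounded amount of energy.
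\end{abstract}

\maketitle

\section{Introduction}

\subsection{Problem formulation and main results}

The spatially homogeneous Boltzmann equation governs the velocity distribution of a dilute gas whose particles collide in pairs. For long-range forces the collision operator acts as a fractional diffusion, so one expects a solution to forget the height of its initial datum at once. For very soft potentials two effects work against this: the kernel is strongly singular at small relative speed, and the diffusion is weak at large speed. We study
\begin{equation}\label{eq:B}
 \partial_tf=Q(f,f)=\int_{\R^3}\int_{S^2}B\,(f'f_*'-ff_*)\dd\sigma'\dd v_*,
\end{equation}
where $f_*,f',f_*'$ are the values of $f$ at $v_*,v',v_*'$, and
\[
 c=\frac{v+v_*}2,\quad r=|v-v_*|,\quad \sigma=\frac{v-v_*}r,\quad
 v'=c+\frac r2\sigma',\quad v_*'=c-\frac r2\sigma',\quad \cos\theta=\sigma\cdot\sigma'.
\]
After the usual symmetrization, the kernel is
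\begin{equation}\label{eq:kernel}
 B=r^\gamma b(\cos\theta),\qquad b(\cos\theta)\approx\theta^{-2-2s}\one_{\{\theta\le\pi/2\}},\qquad
 \tfrac12\le s<1,\quad -3<\gamma<-2s .
\end{equation}
The very soft inverse power laws correspond to $\gamma=1-4s$ with $1/2<s<1$.

Let $\cL=\sigma\times\nabla_\sigma$. Following Imbert, Silvestre and Villani \cite{ISV}, let $\Lambda_b$ be the largest constant such that every smooth, positive, even function $F$ on $S^2$ satisfies
\begin{equation}\label{eq:ISV}
 \frac12\iint bF\,\bigl|(\cL\log F)'-\cL\log F\bigr|^2\dd\sigma'\dd\sigma
 \ge\Lambda_b\iint b\,\frac{(F'-F)^2}{F'+F}\dd\sigma'\dd\sigma .
\end{equation}
Here a prime denotes evaluation at $\sigma'$. The left side is $\int F\,\Gamma^2_{\cB,\Delta}(\log F,\log F)$ in the notation of \cite{ISV}. Throughout the paper we assume \eqref{eq:kernel} and
\begin{equation}\label{eq:S}
 |\gamma|<2\sqrt{\Lambda_b}.
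\end{equation}
It is proved in \cite{ISV} that $\Lambda_b\ge1$ for every $b$, so \eqref{eq:S} is automatic for $\gamma>-2$. It is also proved there that $\Lambda_b\ge3$ for kernels subordinate to the heat kernel, such as the kernel of $(-\Delta_{S^2})^s$. For these kernels \eqref{eq:S} holds in the whole range \eqref{eq:kernel}. For the exact inverse power law kernels with $s\ge3/4$, condition \eqref{eq:S} is checked in the appendix of \cite{ISV} by a numerical comparison with subordinate kernels.

A \emph{smooth solution} is a nonnegative solution $f\in C([0,T]\times\R^3)\cap C^1((0,T];\mathcal S(\R^3))$ such that $\la v^Nf$ is bounded for every $N$, where $\la v=(1+|v|^2)^{1/2}$. Every nonnegative datum in $C_c^\infty$ generates a global smooth solution, by \cite[Theorems 1.6 and 2.1]{ISV} and the local theory of \cite{HST}. We assume
\begin{equation}\label{eq:macro}
 \int f_0\dd v=1,\qquad\int|v|^2f_0\dd v\le E,\qquad\int f_0\log f_0\dd v\le H .
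\end{equation}
These bounds persist in time. Unless stated otherwise, the constants $C,c_0>0$ and those implicit in $\lesssim$ and $\approx$ depend only on $B$, $E$ and $H$.

\begin{theorem}[Macroscopic $L^\infty$ bound]\label{thm:main}
Suppose that
\begin{equation}\label{eq:range}
 \gamma+4s>\min\bigl\{\tfrac43s,\ 2\sqrt{s(1-s)}\bigr\}.
\end{equation}
Then for every $\tau>0$ there is a constant $C(B,E,H,\tau)$ such that every smooth solution of \eqref{eq:B} with \eqref{eq:macro} satisfies
\[
 \sup_{\tau\le t\le T}\|f(t)\|_{L^\infty(\R^3)}\le C(B,E,H,\tau).
\]
\end{theorem}

Since $2\sqrt{s(1-s)}<1$ for $s>1/2$, condition \eqref{eq:range} holds for all very soft inverse power laws. The next theorem shows that the threshold is exact.

\begin{theorem}[Failure below the threshold]\label{thm:fail}
Suppose that $\gamma+4s<\min\{\frac43s,2\sqrt{s(1-s)}\}$. Then for every $\tau>0$ there are $E,H$ and a sequence of global smooth solutions $f_n$ satisfying \eqref{eq:macro} such that
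\[
 \inf_{0\le t\le\tau}\|f_n(t)\|_{L^\infty(\R^3)}\longrightarrow\infty .
\]
\end{theorem}

We do not treat the case of equality, nor the range $s<1/2$, which contains no very soft inverse power law.

The proof of Theorem~\ref{thm:main} starts from an estimate for the weighted Fisher information
\[
 I(f)=\int\omega\,\frac{|\nabla f|^2}f\dd v,\qquad\omega(v)=\la v^{-2}.
\]

\begin{theorem}\label{thm:fisher}
If $\gamma+5s\ge1$, then every smooth solution with \eqref{eq:macro} satisfies
\[
 I(f(t))\le C\bigl(1+t^{-1/s}\bigr),\qquad 0<t\le T .
\]
\end{theorem}

Because the constant in Theorem~\ref{thm:main} involves no further norm of the datum, the bound passes to rough data.

\begin{corollary}\label{cor:weak}
Assume \eqref{eq:range}, and let $f_0\ge0$ satisfy \eqref{eq:macro}. Then \eqref{eq:B} has a weak solution on $(0,\infty)$ that is weakly continuous from $[0,\infty)$ to $L^1$, equals $f_0$ at $t=0$, and obeys the bound of Theorem~\ref{thm:main} for every $\tau>0$.
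\end{corollary}

\subsection{Background and related works}

Silvestre \cite{Sil} proved an $L^\infty$ bound in terms of mass, energy and entropy for $\gamma+2s>0$. For very soft potentials his estimate needs an additional weighted $L^p$ bound, and the lack of upper bounds in this range, even for homogeneous solutions, is among the problems discussed in his survey \cite{Sil2}. Weak solutions were constructed by Villani \cite{VilH}. Their singular times were studied by Golse, Imbert and Silvestre \cite{GIS}, and conditional integrability was obtained in \cite{AGL}.

Guillen and Silvestre \cite{GS} showed that the Fisher information decreases along the Landau equation. Imbert, Silvestre and Villani \cite{ISV} proved the same for \eqref{eq:B} and deduced global existence for bounded data with fast polynomial decay. See \cite{VilF} for further regularity estimates and \cite{DGJ} for well-posedness in critical Sobolev spaces. In the very soft range these bounds depend on higher moments and on some integrability or regularity of the datum beyond \eqref{eq:macro}. He and Ji \cite{HJ} showed that slow decay of the datum limits Sobolev smoothing for soft potentials. Theorem~\ref{thm:fail} is an obstruction of a similar nature at the level of $L^\infty$.

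For the Landau--Coulomb equation, generation of Fisher information under moment assumptions is due to \cite{DGGL,Ji}. A purely macroscopic $L^\infty$ bound was asked for in \cite{GGL} and proved by Xu \cite{Xu}. We use two techniques of \cite{Xu}. One is to estimate a negatively weighted Fisher information by comparing its weight with a collision invariant one, treating nearby and separated pairs differently. The other is to keep the dissipation among high-density particles, and to combine it on radially aligned cells with the transverse diffusion produced by the bulk. The estimates of \cite{Xu} rest on the differential structure of the Landau operator, and the nonlocal counterparts needed here are proved below. De Giorgi's method for truncated entropies goes back to \cite{GGIV}. We also use the coercivity theorem of Gressman and Strain \cite{GrS}.

\subsection{Main difficulties and proof strategy}

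We write
\[
 \lambda=-\gamma-2s>0,\qquad\beta=(|\gamma|-2)_+<1 .
\]

\noindent\textbf{Difficulties:}
\begin{enumerate}
\item \emph{A weighted Fisher estimate without a Hessian.} The weight $\omega$ varies on each collision sphere, which creates an error of first order in $r$. The dissipation controls only $s$ derivatives of $\nabla\log f$, so this error cannot be moved onto $D^2\log f$.

\item \emph{Weak diffusion at large speed.} The following heuristic explains \eqref{eq:range}. At speed $V$ the energy allows a packet of mass $V^{-2}$. In unit time the bulk spreads it over a tangential width $w=V^{-\lambda/2s}$ and a radial width $w/V$. The resulting height $V^{3\lambda/2s-1}$ is bounded only if $\gamma+4s\ge4s/3$. Collisions inside the packet thicken it to a width $h$ with $h^{2s}=V^{-2}w^{-\lambda}$. This gives the height $V^{1/s-1-(1-\lambda/2s)^2}$, whose exponent vanishes at $\gamma+4s=2\sqrt{s(1-s)}$. Inverse power laws with $\gamma<-2$ depend on this second, nonlinear mechanism.
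\end{enumerate}

\noindent\textbf{Strategies:}
\begin{enumerate}
\item \emph{Higher integrability of the score (Sections~\ref{sec:lift}--\ref{sec:coer}).} We symmetrize the first-order error and bound it by the spherical dissipation and a weighted integral of $f|\nabla\log f|^{2+2s}$. An integration by parts on collision spheres, at a scale adapted to the size of the score, shows that the dissipation controls this integral.

\item \emph{Escape from thin layers (Sections~\ref{sec:ent}--\ref{sec:DG}).} A four-point inequality isolates a nonnegative quadratic dissipation in the truncated entropy balance. If the bulk dissipates little, then an upper level set is mostly a union of thin spherical layers. A collision between two particles of these layers usually sends both out of them, so the quadratic dissipation is large.
\end{enumerate}

Theorem~\ref{thm:fisher} is proved in Section~\ref{sec:coer}, Theorem~\ref{thm:main} and Corollary~\ref{cor:weak} in Section~\ref{sec:DG}, and Theorem~\ref{thm:fail} in Section~\ref{sec:fail}.

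\section{The lifted Fisher identity for jumps}\label{sec:lift}

\subsection{Notation and elementary estimates}

We put $F=ff_*$ and write $\iiint$ for integration in $(v,v_*,\sigma')$. A \emph{collision sphere} is a set of pairs with fixed $(c,r)$, and $\dd v\dd v_*=r^2\dd c\dd r\dd\sigma$. The quantity
\[
 U=(\la v^2+\la{v_*}^2)^{1/2}\ge r/2
\]
is constant on collision spheres. Let $\cB G=\int b\,(G'-G)\dd\sigma'$, so that $Q(f,f)=\int r^\gamma\cB F\dd v_*$. The entropy dissipation is $D(f)=\frac14\iiint B(F'-F)\log(F'/F)$.

Singular angular integrals are computed by first taking the \emph{azimuthal mean}, that is, the mean in $\sigma'$ at fixed $\sigma$ and $\theta$. The azimuthal mean of $\sigma'-\sigma$ is $(\cos\theta-1)\sigma$, and
\begin{equation}\label{eq:ang}
 \int_{\theta\le\vartheta}b\,\theta^2\dd\sigma'\lesssim\vartheta^{2-2s},\qquad
 \int_{\theta>\vartheta}b\dd\sigma'\lesssim\vartheta^{-2s}.
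\end{equation}
If $|\nabla^j\phi|\lesssim x^{-j}$ for $j=0,1,2$ and some $x>0$, then the weak form of \eqref{eq:B} satisfies
\begin{equation}\label{eq:weak}
 \frac{\dd}{\dd t}\int f\phi=\frac12\iint Fr^\gamma\cB(\phi+\phi_*),\qquad
 |\cB(\phi+\phi_*)|\lesssim(r/x)^{2s}.
\end{equation}
For $r>x$ this follows from \eqref{eq:ang} with $\vartheta=x/r$. For $r\le x$, the first two derivatives of $\phi+\phi_*$ in $\sigma$ are $O(r^2/x^2)$.

We use the change of variables behind the cancellation lemma of \cite{ADVW}. Fix $v_*$ and put $y=v'$, $\bar r=|y-v_*|$. Then
\begin{equation}\label{eq:change}
 v=y+\bar r\tan\tfrac\theta2\;e,\qquad r=\frac{\bar r}{\cos\frac\theta2},\qquad
 \dd v\dd\sigma'=\cos^{-3}\tfrac\theta2\,\sin\theta\dd\theta\dd e\dd y,
\end{equation}
where $e$ runs over the unit circle orthogonal to $y-v_*$.

The bounds \eqref{eq:macro} control $\int f|\log f|$. Hence there are constants $R_0,K_0$ with
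\begin{equation}\label{eq:bulk}
 \int_{B_{R_0}}\min(f,K_0)\dd v\ge\tfrac34 .
\end{equation}
Finally, $\|\nabla\sqrt{\omega f}\|_2^2\lesssim1+I(f)$. The Sobolev, Hardy and Cauchy--Schwarz inequalities give
\begin{equation}\label{eq:conseq}
 \|\omega f\|_{L^3}+\sup_v\int\frac{\omega_*f_*}{|v-v_*|^2}\dd v_*+\|\nabla f\|_{L^1}^2\lesssim1+I(f).
\end{equation}

\subsection{The identity on a collision sphere}

Call $f$ \emph{admissible} if it is smooth, $\la v^{20}f$ has a positive lower bound, and $\la v^{20}\partial^\alpha f$ is bounded for every $\alpha$. We also require mass in $[1,2]$, energy at most $E+1$ and entropy at most $H+1$. The derivatives of $\log f$ are then bounded, so all integrals in the computations below converge. Until Section~\ref{sec:approx}, $f$ is admissible and $\gamma+5s\ge1$.

Put $p=\nabla\log f$, $\xi=\nabla_{v,v_*}\log F=(p,p_*)$, and $\be=\nabla_{v,v_*}r=(\sigma,-\sigma)$. As in \cite{Vil98,ISV}, let
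\[
 P=\cos\theta\,\Id+\sigma\otimes\sigma'-\sigma'\otimes\sigma .
\]
On the plane spanned by $\sigma,\sigma'$ this matrix is the rotation that takes $\sigma'$ to $\sigma$. It multiplies the unit normal $n$ of that plane by $\cos\theta$. Define $\bP$ on $\R^6$ by $\bP(x,x)=(x,x)$ and $\bP(x,-x)=(Px,-Px)$, and set $\eta=\bP^\top\xi$. Exchanging $\sigma$ and $\sigma'$ transposes $\bP$. Moreover $|\eta|\le|\xi|$, and $\eta-\xi$ is $O(\theta|\xi|)$ with azimuthal mean $O(\theta^2|\xi|)$.

For a symmetric matrix field $S$ on a collision sphere, write $|\xi|_S^2=\xi\cdot S\xi$ and $y=\xi\cdot S\be$, and define
\[
 \cT[S]=\iint bF\Bigl(-|\xi'-\eta|^2_{S'}+|\eta|_{S'}^2-|\xi|_S^2+\frac{2\gamma a}r(y'-y)\Bigr)\dd\sigma'\dd\sigma,
 \qquad a=\Bigl(1-\frac{F'}F\Bigr)_+ .
\]
Let $\dot I=\int\omega(2p\cdot\nabla Q-|p|^2Q)$ be the derivative of $I$ at $f$ in the direction $Q=Q(f,f)$.

\begin{lemma}\label{lem:id}
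With $S=\operatorname{diag}(\omega\,\Id,\omega_*\Id)$, we have $2\dot I=\iint r^{\gamma+2}\,\cT[S]\dd c\dd r$.
\end{lemma}

\begin{proof}
By symmetry in $v$ and $v_*$,
\[
 2\dot I=\iint\bigl(2\xi\cdot S\nabla(r^\gamma\cB F)-|\xi|_S^2\,r^\gamma\cB F\bigr)\dd v\dd v_* .
\]
The operator $\cB$ commutes with $\nabla_c$, $\partial_r$ and $\cL$. Also $\nabla_\sigma=-\sigma\times\cL$, and $-\sigma\times(\sigma'\times x)=Px$ for $x\perp\sigma'$. Therefore
\[
 r^{-\gamma}\nabla(r^\gamma\cB F)=\int b\,(F'\bP\xi'-F\xi)\dd\sigma'+\frac\gamma r\,\be\,\cB F .
\]
The contribution of one sphere, divided by $r^{\gamma+2}$, is thus
\[
 \iint b\bigl(2F'\xi\cdot S\bP\xi'-F'|\xi|_S^2-F|\xi|_S^2\bigr)+\frac{2\gamma}r\int y\,\cB F .
\]
Exchange $\sigma$ and $\sigma'$ in the two terms containing $F'$, and complete the square. For the last term, use $\int y\,\cB F=\iint b(F-F')_+(y'-y)$. These steps are first done for $b\one_{\{\theta>1/j\}}$, and then $j\to\infty$.
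\end{proof}

Define $d\ge0$ by $d^2=|\xi'-\eta|^2+|\xi|^2-|\eta|^2=|\xi|^2+|\xi'|^2-2\xi\cdot\bP\xi'$, and put
\[
 \cG=\iint bFd^2,\qquad\cH=\frac1{r^2}\iint b\,\frac{(F'-F)^2}{F'+F}\gtrsim\iint bF\,\frac{a^2}{r^2}.
\]
The next lemma is the argument of \cite{ISV}, with the remainder retained.

\begin{lemma}\label{lem:const}
$\cT[\Id]\le-c_0(\cG+\cH)$.
\end{lemma}

\begin{proof}
Write $[X]=X'-X$. Then
\[
 d^2=\tfrac12\bigl|[\nabla_c\log F]\bigr|^2+2[\partial_r\log F]^2+2r^{-2}\bigl|[\cL\log F]\bigr|^2 .
\]
Let $\cG_r$ and $\cG_\sigma$ be the contributions of the last two terms to $\cG$. Then $\cG_r=\iint b(F+F')[\partial_r\log F]^2$. Since $F$ is even in $\sigma$, \eqref{eq:ISV} gives $\cG_\sigma\ge4\Lambda_b\cH$. For $S=\Id$ we have $y=2\partial_r\log F$, so
\[
 \cT[\Id]=-\cG-\frac{2\gamma}r\iint b\,[F]\,[\partial_r\log F]
 \le-\cG+2|\gamma|\sqrt{\cG_r\cH}\le-\Bigl(1-\frac{|\gamma|}{2\sqrt{\Lambda_b}}\Bigr)\cG .
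\]
The claim follows from \eqref{eq:S} and $\cH\lesssim\cG$.
\end{proof}

\section{The errors produced by the weight}\label{sec:err}

Set $\mu=3-s-\gamma$ and
\[
 J=\iiint b\,U^{\gamma-2}F|\xi'-\xi|^2,\qquad M=\int\la v^{-\mu}f|p|^{2+2s}\dd v .
\]
Note that $\gamma+1+3s\ge2-2s>0$.

\begin{proposition}\label{prop:err}
For all small $\delta>0$, with $c_0$ and $C$ independent of $\delta$,
\[
 \dot I\le-c_0J+C\delta^{\gamma+1+3s}M+C_\delta\bigl((1+I)^{1+\beta/2}+D(f)\bigr).
\]
\end{proposition}

We prove this by splitting the integral of Lemma~\ref{lem:id} at $r=\delta$.

\subsection{Estimate for nearby pairs}

Let $r\le\delta\le1$ and $\varkappa=r/\la c$. Write $S=\omega(c)(\Id+\tilde S)$. Then $|\tilde S|\lesssim\varkappa$ and $|\tilde S'-\tilde S|\lesssim\varkappa\theta$. In $\cT[\tilde S]$, the first term of the integrand is $O(\varkappa d^2)$, and $|y'-y|\lesssim\varkappa(d+\theta|\xi|)$.

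For the two remaining terms, define $\bR$ as $\bP$ was defined, with $P$ replaced by the rotation $P+(1-\cos\theta)n\otimes n$. Only the component along $n$ is affected, and
\[
 |\bR^\top\xi-\eta|^2=\tan^2\tfrac\theta2\,(|\xi|^2-|\eta|^2)\le\theta^2d^2 .
\]
Hence $|\bR\xi'-\xi|\lesssim d$, and
\[
 |\eta|^2_{\tilde S'}-|\xi|^2_{\tilde S}=\xi\cdot A\xi+O(\varkappa\theta d|\xi|),\qquad
 A=\bR\tilde S'\bR^\top-\tilde S=O(\varkappa\theta).
\]
Exchanging $\sigma$ and $\sigma'$ turns $A$ into $-\bR^\top A\bR$. It follows that
\[
 \iint bF\,\xi\cdot A\xi=\frac12\iint b\,\bigl(F\,\xi\cdot A\xi-F'\,\bR\xi'\cdot A\bR\xi'\bigr).
\]
The last integrand is symmetric under the exchange, so it suffices to bound it where $F\ge F'$. There it is at most $Cb\varkappa\theta F(a|\xi|^2+d|\xi|+d^2)$ in absolute value. Altogether,
\[
 |\cT[\tilde S]|\lesssim\varkappa\iint bF\Bigl(d^2+\frac ar(d+\theta|\xi|)+\theta d|\xi|+\theta a|\xi|^2\Bigr).
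\]
Since $0\le a\le1$ and $(1+s)/s\ge2$, Young's inequality gives $aX\le\varepsilon a^2+C_\varepsilon X^{1+s}$ for $X\ge0$. We apply this to the last term with $X=r^2\varkappa\theta|\xi|^2$, and note that $\int b\,\theta^{1+s}\dd\sigma'<\infty$. We apply the usual Young inequality to the other terms. For $\varepsilon$ and $\delta$ small, Lemma~\ref{lem:const} yields
\begin{equation}\label{eq:near}
 \cT[S]\le-c_0\,\omega(c)\cG+C\omega(c)\int F\bigl(\varkappa^2|\xi|^2+r^{2s}\varkappa^{1+s}|\xi|^{2+2s}\bigr)\dd\sigma .
\end{equation}

We integrate against $r^{\gamma+2}\dd c\dd r$, using $\la v\approx\la{v_*}\approx\la c$. By \eqref{eq:conseq} and H\"older's inequality, the first error contributes at most
\[
 CI\sup_v\int_{r\le1}\omega_*f_*r^{\gamma+2}\dd v_*\lesssim(1+I)^{1+\beta/2}.
\]
The energy bound gives $\int_{r\le1}f_*\dd v_*\lesssim\la v^{-2}$. Since $\mu\le5+s$, the second error contributes at most
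\[
 C\delta^{\gamma+1+3s}\int\la v^{-5-s}f|p|^{2+2s}\le C\delta^{\gamma+1+3s}M .
\]

\subsection{Estimate for separated pairs}

Let $r>\delta$. Implicit constants in the error estimates may now depend on $\delta$. Since $0\le S'\le\Id$, Young's inequality gives
\begin{equation}\label{eq:far}
 \cT[S]\le-\frac12\iint bF|\xi'-\eta|_{S'}^2+C\cH
 +\iint bF\Bigl(|\eta|^2_{S'}-|\xi|_S^2+|\eta\cdot S'\be'-\xi\cdot S\be|^2\Bigr).
\end{equation}
The integral of $r^{\gamma+2}\cH$ over $\{r>\delta\}$ is $\lesssim D(f)$. To treat the last term we first show that
\begin{equation}\label{eq:omega}
 r^\gamma\int b\,\theta^2\omega'\dd\sigma'\lesssim U^{-2}.
\end{equation}
If $r\le U/4$, then $\la{v'}\gtrsim U$ and this is clear. If $r>U/4$, let $\sigma_0$ minimize $|v'|$ on the sphere. Then $|v'|\ge r|\sigma'-\sigma_0|/4$. By rearrangement, the integral in \eqref{eq:omega} is at most
\[
 C\int_0^\pi\frac{t^{1-2s}}{1+r^2t^2}\dd t\lesssim r^{2s-2}.
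\]
This proves \eqref{eq:omega}, because $\gamma+2s<0$.

By symmetry it suffices to consider the $v$-components in \eqref{eq:far}. Let $p+\zeta$ be the $v$-component of $\eta$, and put $\vartheta=\la v/(2U)$. For $\theta\le\vartheta$ we have $|v'-v|\le\la v/2$. Thus $\omega'\approx\omega$, and $\omega'-\omega$ is $O(\omega\theta/\vartheta)$ with azimuthal mean $O(\omega\theta^2/\vartheta^2)$. In this range we expand
\[
 \omega'|p+\zeta|^2-\omega|p|^2=(\omega'-\omega)|p|^2+2\omega\,p\cdot\zeta+2(\omega'-\omega)\,p\cdot\zeta+\omega'|\zeta|^2 .
\]
For $\theta>\vartheta$ we bound the left side by $C\omega'(|p|^2+\theta^2|\xi|^2)$. In both ranges,
\[
 |\omega'(p+\zeta)\cdot\sigma'-\omega\,p\cdot\sigma|^2\lesssim(\omega'-\omega)^2|p|^2+\omega'\theta^2|\xi|^2 .
\]
After integration against $r^\gamma b\dd\sigma'$, these terms are therefore bounded above by a constant times
\[
 r^\gamma\bigl(\vartheta^{-2}|p|^2+|\xi|^2\bigr)\int b\,\theta^2\omega'\dd\sigma'+r^\gamma\vartheta^{-2s}\omega|p|^2\lesssim|\xi|_S^2 .
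\]
Here we used \eqref{eq:omega} and $\vartheta^{-1}\lesssim r$. So the last term of \eqref{eq:far} contributes at most $C_\delta I$.

Finally, $\omega(c)\ge U^{-2}$ and $S'\ge U^{-2}\Id$. The negative terms of \eqref{eq:near} and \eqref{eq:far} therefore contribute at most $-c_0\iiint BU^{-2}F|\xi'-\eta|^2$, with $c_0$ independent of $\delta$. This is at most $-c_0J+CI$, because $r^\gamma\ge(2U)^\gamma$ and $|\xi'-\xi|\le|\xi'-\eta|+C\theta|\xi|$. Proposition~\ref{prop:err} follows.

\section{Coercivity, approximation, and proof of Theorem~\ref{thm:fisher}}\label{sec:coer}

\subsection{Higher integrability of the score}

\begin{lemma}\label{lem:sphere}
Let $F>0$ and $y$ be a smooth function and a smooth $\R^3$-valued function on $S^2$, and put $x=\cL\log F$. Let $K,\Theta\ge1$, and let $\mathsf A$ be a $K$-Lipschitz matrix field on $S^2$ with operator norm at most $1$. Put $Y=|y|+|x|/\Theta$. Then for every $\varepsilon>0$,
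\[
 \Bigl|\int F|y|^{2s}x\cdot\mathsf Ay\Bigr|\le\varepsilon\int FY^{2+2s}
 +C_\varepsilon\Theta^{2-2s}\iint bF|y'-y|^2+C_\varepsilon\Theta^3K^{2+2s}\int F .
\]
\end{lemma}

\begin{proof}
The maps $\Pi_N(y)=(1-N/|y|)_+\,y$ are $1$-Lipschitz, and
\[
 |y|^{2s}y=2s(2s+1)\int_0^\infty N^{2s-1}\Pi_N(y)\dd N .
\]
The range $N<K$ contributes at most $C\Theta K^{2s}\int FY^2$. This is acceptable by Young's inequality, since $(1+s)/s\le3$.

For $N\ge K$ put $t=(N\Theta)^{-1}\le1$ and $G=\mathsf A\Pi_N(y)$. Let $\bar G$ be the convolution of $G$ with a standard rotation invariant mollifier supported in $\{\theta\le t\}$. The components of $\cL$ are divergence free, so
\[
 \int Fx\cdot G=\int Fx\cdot(G-\bar G)-\int F\,\cL\cdot\bar G .
\]
Consequently
\[
 \Bigl|\int Fx\cdot G\Bigr|\lesssim t^{-2}\iint_{\theta\le t}F\,\Theta(Y+N)|G'-G| .
\]
For $\theta\le t$ we have $|G'-G|\le|\Pi_N(y')-\Pi_N(y)|+Kt|y|\one_{\{|y|>N\}}$. If $Y\le N/2$, the first term vanishes unless $|y'-y|\ge N/2$. Hence in all cases
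\[
 \Theta(Y+N)|G'-G|\le\varepsilon Y^2\one_{\{Y>N/2\}}+C_\varepsilon\Theta^2|y'-y|^2+C(K/N)^sY^2\one_{\{Y>N\}} .
\]
Multiply by $N^{2s-1}$ and integrate over $N\ge K$. The first term gives $C\varepsilon Y^{2+2s}$. The third gives $CK^sY^{2+s}\le\varepsilon Y^{2+2s}+C_\varepsilon K^{2+2s}$. For the second, use
\[
 \int_K^\infty N^{2s-1}t^{-2}\one_{\{\theta\le t\}}\dd N\lesssim\Theta^{-2s}\theta^{-2-2s}\one_{\{\theta\le1\}}\lesssim\Theta^{-2s}b .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:coer}
$I^{1+s}\lesssim M\lesssim J+I+1$.
\end{lemma}

\begin{proof}
The condition $\gamma+5s\ge1$ means $\mu\le2+4s$. H\"older's inequality then gives $I^{1+s}\le M(\int\la v^2f)^s$, which is the first bound.

On a collision sphere, $x=\cL\log F=\frac12(v-v_*)\times(p-p_*)$. So $|x'-x|\lesssim U(|\xi'-\xi|+\theta|\xi|)$. Lemma~\ref{lem:sphere} with $y=x$, $\mathsf A=\Id$ and $K=\Theta=1$ gives $\int F|x|^{2+2s}\lesssim\iint bF|x'-x|^2+\int F$. Integrating over all spheres, we obtain
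\begin{equation}\label{eq:x}
 \iint U^{\gamma-4}F|x|^{2+2s}\dd v\dd v_*\lesssim J+I+1 .
\end{equation}

We now recover $p$ from $x$ by testing in $v_*$, a device due to Desvillettes \cite{Des}. Let $0\le\chi\le1$ be a fixed smooth compactly supported function equal to $1$ on $B_{R_0}$. Let $\bar v$ be the barycenter of $\chi f$, and let $\mathsf C=\int\chi f\,(v-\bar v)\otimes(v-\bar v)$. By \eqref{eq:bulk}, $\mathsf C\ge c_0\Id$. The field $m(v)=\chi(v)\mathsf C^{-1}(v-\bar v)$ is thus bounded in $C^1$, and
\[
 \int f_*\,(v-v_*)\otimes m_*\dd v_*=-\Id .
\]
Expand the cross products, and integrate by parts the term containing $f_*p_*=\nabla f_*$. This gives
\[
 \int f_*\,x\cdot(p\times m_*)\dd v_*=|p|^2+O(\la v|p|).
\]
Multiply by $\la v^{-\mu}f|p|^{2s}$ and integrate. By Young's inequality and $\mu\ge2+2s$,
\[
 M\lesssim1+\Bigl|\iint U^{-\mu}F|p|^{2s}x\cdot\mathsf Ap\dd v\dd v_*\Bigr|,\qquad
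 \mathsf Ay=(U/\la v)^\mu\,y\times m_* .
\]
On the support of $m_*$ we have $U\approx\la v$. So on each collision sphere $\mathsf A$ is bounded and has Lipschitz constant $O(U)$. Apply Lemma~\ref{lem:sphere} to a constant multiple of $\mathsf A$, with $y=p$, $K=U$ and $\Theta=U^{1/2}$. The weights that appear are
\[
 U^{-\mu}\le\la v^{-\mu},\qquad U^{-\mu}\Theta^{-2-2s}=U^{\gamma-4},\qquad
 U^{-\mu}\Theta^{2-2s}=U^{\gamma-2},\qquad U^{-\mu}\Theta^3K^{2+2s}\le U^2 .
\]
With \eqref{eq:x} we get $M\le C\varepsilon M+C_\varepsilon(J+I+1)$. Since $M<\infty$, the second bound follows.
\end{proof}

We combine Lemma~\ref{lem:coer} with Proposition~\ref{prop:err} and fix $\delta$ small. Since $\beta/2<s$, every admissible $f$ satisfies
\begin{equation}\label{eq:ric}
 \dot I\le-c_0I^{1+s}+C+C_1D(f).
\end{equation}

\subsection{Approximation and completion of the proof}\label{sec:approx}

Let $f$ be a smooth solution and fix $t>0$. For small $\varepsilon$, the function $f_\varepsilon=f+\varepsilon\la v^{-20}$ is admissible at all times in $[t/2,t]$.

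Suppose that $g_1,g_2$ and all their derivatives are $O(\la v^{-20})$. Then $\cB(g_1\otimes g_2)=O(U^{-18})$, and so $Q(g_1,g_2)=O(\la v^{-15})$. Since $Q$ obeys the Leibniz rule, it follows that
\[
 \partial_tf_\varepsilon=Q(f_\varepsilon,f_\varepsilon)+R_\varepsilon,\qquad
 |R_\varepsilon|+|\nabla R_\varepsilon|\le C_f\,\varepsilon\la v^{-15}.
\]
The contribution of $R_\varepsilon$ to the derivative of the entropy is $O(\varepsilon|\log\varepsilon|)$. Its contribution to the derivative of $I(f_\varepsilon)$ is at most
\[
 C_f\,\varepsilon+C_f\int_{\{f>0\}}\frac{\varepsilon\la v^{-20}}{f_\varepsilon}\,\la v^5\,\frac{|\nabla f|^2}f\dd v .
\]
Since $f\ge0$ is a Schwartz function, Taylor's formula gives $|\nabla f|^2\le C_f\la v^{-10}f$. By dominated convergence, both contributions tend to zero in $L^1(t/2,t)$.

Put $Z_\varepsilon=I(f_\varepsilon)+C_1(\int f_\varepsilon\log f_\varepsilon+C_2)$, where $C_2$ is chosen so that the bracket lies in $[0,C]$. By \eqref{eq:ric},
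\[
 Z_\varepsilon'\le C-c_0Z_\varepsilon^{1+s}+e_\varepsilon,\qquad\|e_\varepsilon\|_{L^1(t/2,t)}\to0 .
\]
Comparison with the corresponding differential equation gives $Z_\varepsilon(t)\le C(1+t^{-1/s})+\|e_\varepsilon\|_{L^1}$. Theorem~\ref{thm:fisher} follows from Fatou's lemma.

\section{A localized truncated entropy inequality}\label{sec:ent}

In Sections~\ref{sec:ent}--\ref{sec:DG} we assume \eqref{eq:range}. It implies
\begin{equation}\label{eq:exp}
 \gamma+5s>1,\qquad|\gamma|<\tfrac{10}3s .
\end{equation}
Indeed, the minimum in \eqref{eq:range} is at least $1-s$. For $s\le9/10$ it is also at least $2s/3$, and for $s>9/10$ we have $|\gamma|<3<10s/3$.

Fix $\tau>0$. We work at times in $[\tau/2,\tau]$, and constants may now depend on $\tau$. By Theorem~\ref{thm:fisher}, the left side of \eqref{eq:conseq} is bounded. For a level $k$, put
\[
 u=(\sqrt f-\sqrt k)_+,\quad g=(f-k)_+,\quad l=\min(f,k),\quad\varphi=\log_+(f/k),\quad\psi=f\varphi-g .
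\]

\subsection{A four-point inequality}

We use the function $\mathsf e(X,Y)=X\log(X/Y)-X+Y\ge(\sqrt X-\sqrt Y)^2$.

\begin{lemma}\label{lem:four}
The quantity
\[
 \Gamma=(F'-F)(\varphi'+\varphi_*'-\varphi-\varphi_*)+(l_*-l_*')(g'-g)+(l-l')(g_*'-g_*)
\]
is nonnegative. If $u'\le u/2$ and $u_*'\le u_*/2$, then $\Gamma\ge\frac12u^2u_*^2$.
\end{lemma}

\begin{proof}
By homogeneity we take $k=1$. Put $\Phi=\max(f,1)\max(f_*,1)$. We show that $\Gamma\ge0$, and that $\Gamma\ge\mathsf e(\Phi,\Phi')$ when $f,f_*\ge1$.

While one of the four values $f,f_*,f',f_*'$ ranges over $[0,1]$, the quantity $\Gamma$ is affine in it and $\Phi,\Phi'$ do not change. So we may assume that each value is $0$ or at least $1$. If $f,f_*\ge1$, direct computation gives
\[
 \Gamma-\mathsf e(\Phi,\Phi')=
 \begin{cases}
 \mathsf e(\Phi',\Phi)&\text{if }f',f_*'\ge1,\\
 f(f_*-1)&\text{if }f'\ge1,\ f_*'=0,\\
 f_*(f-1)&\text{if }f'=0,\ f_*'\ge1,\\
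 (f-1)(f_*-1)&\text{if }f'=f_*'=0 .
 \end{cases}
\]
Nonnegativity for $f',f_*'\ge1$ follows by symmetry. In the remaining cases $F=F'=0$. Up to symmetry, either $f=f'=0$ and $\Gamma=0$, or $f=f_*'=0$ and $\Gamma=l_*g'+l'g_*\ge0$.

For the last assertion we may assume $uu_*>0$. Then
\[
 \sqrt\Phi-\sqrt{\Phi'}=(1+u)(1+u_*)-(1+u')(1+u_*')\ge\tfrac34uu_* .\qedhere
\]
\end{proof}

\subsection{Localization in velocity}

Fix $v_0\in\R^3$, put $V=\la{v_0}$, and let $R$ be large. There are two cases.
\begin{itemize}
\item \emph{Tail:} $V\ge R$, $L=V/8$ and $1\le k\le2$. Constants are independent of $V$ and $R$.
\item \emph{Core:} $V\le R$, $k\ge1$, and $L\le1$ is a constant with $K_0|B_{4L}|\le1/4$. Constants may depend on $R$, but not on $k$ or $v_0$.
\end{itemize}
Put
\[
 \varrho(v)=(L^2+|v-v_0|^2)^{1/2},\qquad\Omega_\rho=\{\varrho<\rho L\},\qquad
 \fb=L^{-1}f*|\cdot|^{\gamma+1},\qquad\nu=(2|\gamma|-5)_+<1 .
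\]
On $\Omega_4$ we have $\la v\approx V$, and
\begin{equation}\label{eq:coef}
 l*|\cdot|^\gamma\lesssim k^\beta,\qquad\fb\lesssim V^\nu,\qquad\int_{\Omega_4}f^3\lesssim V^6 .
\end{equation}
The third bound follows from \eqref{eq:conseq}. In the core the other two follow from the Hardy bound in \eqref{eq:conseq}, after splitting the first convolution at $r=1/k$ when $|\gamma|>2$. In the tail the first is clear because $l\le2$. For the second, interpolate between $\int_{r\le1}f_*\lesssim V^{-2}$ and $\int_{r\le1}f_*r^{-2}\lesssim V^2$ to get $\int_{r\le1}f_*r^{\gamma+1}\lesssim V^{2|\gamma|-4}$.

Let $\rho\ge2$ and $\delta>0$ satisfy $\rho+2\delta\le4$, and put $\ell=\delta L$. Let $\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,\rho L]$ and to $0$ on $[\rho L+\ell,\infty)$, with $|\chi^{(j)}|\lesssim\ell^{-j}$. Define
\[
 W=\chi(\varrho(v)),\qquad\overline W=\chi\bigl(\varrho(c)+r/2\bigr).
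\]
The weight $\overline W$ is constant on collision spheres. Since $\varrho$ is $1$-Lipschitz,
\begin{equation}\label{eq:W}
 0\le\overline W\le\min(W,W_*,W',W_*'),\qquad W-\overline W\lesssim r/\ell,\qquad
 |D_v^2\overline W|\lesssim\ell^{-2}+(\ell r)^{-1}.
\end{equation}

Let $\mathsf d(v,y)^2=|v-y|^2+\frac14(|v|^2-|y|^2)^2$, and define
\[
 \cA(u;\Omega)=\iint_{\Omega\times\Omega,\ \mathsf d\le1}(\la v\la y)^{\frac{1-\lambda}2}\,\frac{(u(v)-u(y))^2}{\mathsf d(v,y)^{3+2s}}\dd v\dd y .
\]
We use \cite[Theorem 1]{GrS} in the following form. If $0\le q\le K_0\one_{B_{R_0}}$ and $\int q\ge1/2$, then every compactly supported Lipschitz function $\phi$ satisfies
\begin{equation}\label{eq:GrS}
 \cA(\phi;\R^3)\lesssim\iiint Bq_*(\phi'-\phi)^2 .
\end{equation}
The two dissipation terms that we keep are
\[
 \cA=\cA(u;\Omega_\rho),\qquad
 \cN=\iiint Bu^2u_*^2\,\one_{\{v\in\Omega_{\rho-\delta},\ r\le\ell,\ u'\le u/2,\ u_*'\le u_*/2\}} .
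\]

\begin{proposition}\label{prop:ent}
In both cases,
\[
 \frac{\dd}{\dd t}\int W\psi+c_0(\cA+\cN)\le C\delta^{-5}\int_{\Omega_{\rho+2\delta}}f\varphi\,(k^\beta+\fb)\dd v .
\]
\end{proposition}

\begin{proof}
Call a term \emph{harmless} if it is bounded above by the right side. Recall that $f\varphi=\psi+g$, and note that $u^2\le g$ and $\varphi\le g$. The time derivative equals $\iiint BF(W'\varphi'-W\varphi)$. We estimate this expression with $b\one_{\{\theta>1/j\}}$ in place of $b$, uniformly in $j$. The truncated collision operators converge to $Q(f,f)$ locally uniformly, and the dissipation terms pass to the limit by monotone convergence.

\emph{Step 1: long jumps.} Consider $|v'-v|>\ell$. Drop the loss term and apply \eqref{eq:change}. The point $v$ then runs over a subset of a plane through $y$, with $\ell<|v-y|\le\bar r$. The density of the kernel with respect to area on this plane is at most $C\bar r^{\gamma+2s}|v-y|^{-2-2s}\le C\ell^{\gamma-2}$. The integral of $f$ over any plane is at most $\|\nabla f\|_{L^1}\lesssim1$. So long jumps contribute at most $C\ell^{\gamma-2}\int W\varphi$, which is harmless.

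\emph{Step 2: short jumps.} Put $B_\ell=B\one_{\{|v'-v|\le\ell\}}$, $Z=W-\overline W$ and $Z'=W'-\overline W$. Both $B_\ell$ and $\overline W$ have the usual collisional symmetries, so
\[
 \iiint B_\ell\overline WF(\varphi'-\varphi)=-\frac14\iiint B_\ell\overline W\,\Gamma+\iiint B_\ell\overline W\,l_*(g'-g).
\]
If $v\in\Omega_{\rho-\delta}$ and $r\le\ell$, then $\overline W=1$ and $B_\ell=B$. By Lemma~\ref{lem:four}, the first term on the right is at most $-\cN/8$.

Next, $\psi+g'-f\varphi'\ge\mathsf e(\max(f,k),\max(f',k))\ge(u'-u)^2$. Since $Z'\ge0$, this gives
\[
 \iiint B_\ell F(Z'\varphi'-Z\varphi)\le\iiint B_\ell f_*\bigl((W'-W)\psi+(Z'g'-Zg)-Z'(u'-u)^2\bigr).
\]

\emph{Step 3: the error terms.} Define
\[
 \mathcal K(r)=r^\gamma\int_{\theta\le\pi\ell/r}b\,\theta^2\Bigl(\frac r\ell+\frac{r^2}{\ell^2}\Bigr)\dd\sigma'\lesssim\frac{r^{\gamma+1}}\ell+\ell^\gamma .
\]
Then $\int f_*\mathcal K(r)\dd v_*\lesssim\delta^{-3}(1+\fb)$. By Taylor's formula,
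\begin{equation}\label{eq:WK}
 \Bigl|\int B_\ell(W'-W)\dd\sigma'\Bigr|+\int B_\ell(W'-W)^2\dd\sigma'\lesssim\mathcal K(r)\one_{\Omega_{\rho+2\delta}}(v).
\end{equation}
So the term containing $\psi$ is harmless.

For the two terms containing $g$, fix $v_*$. Let $G(y,v)$ denote either $W(y)-\overline W(v,v_*)$ or $\overline W(v,v_*)$. Apply \eqref{eq:change} to the gain term, where the cutoff becomes $\bar r\tan\frac\theta2\le\ell$. In the loss term the cutoff is $\bar r\sin\frac\theta2\le\ell$, and we may reduce it to the same range because $G(y,y)\ge0$. With $z=\bar r\tan\frac\theta2\,e$, we obtain
\begin{multline*}
 \iint B_\ell\bigl(G(v',v)g'-G(v,v)g\bigr)\dd v\dd\sigma'\\
 \le\int g(y)\,\bar r^\gamma\iint_{|z|\le\ell}b\,\bigl(\cos^{-3-\gamma}\tfrac\theta2\;G(y,y+z)-G(y,y)\bigr)\sin\theta\dd\theta\dd e\dd y .
\end{multline*}
The segment from $y$ to $y+z$ stays at distance at least $\bar r$ from $v_*$, and $z$ has mean zero in $e$. By \eqref{eq:W}, the right side is at most
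\[
 C\int_{\Omega_{\rho+2\delta}}g(y)\bigl(\bar r^\gamma G(y,y)+\mathcal K(\bar r)\bigr)\dd y .
\]
For the first choice of $G$ we have $G(y,y)\lesssim\bar r/\ell$, and we integrate against $f_*$. For the second we have $G\le1$, and we integrate against $l_*$ and use \eqref{eq:coef}. Both results are harmless.

\emph{Step 4: diffusion by the bulk.} Let $q=\min(f,K_0)\one_{B_{R_0}\setminus\Omega_4}$. By \eqref{eq:bulk} and the choice of $L$ and $R$, we have $\int q\ge1/2$. Where $q_*>0$ we have $\overline W=0$, so $f_*Z'\ge q_*W'$. Moreover,
\[
 (W'u'-Wu)^2\le2W'(u'-u)^2+2u^2(W'-W)^2 .
\]
For short jumps, the last term is harmless by \eqref{eq:WK}. By \eqref{eq:ang} and \eqref{eq:change}, long jumps contribute at most $C\ell^\gamma\int Wg$ to $\iiint Bq_*(W'u'-Wu)^2$. Hence \eqref{eq:GrS} with $\phi=Wu$ bounds $\cA$ by $C\iiint B_\ell f_*Z'(u'-u)^2$ plus harmless terms. This completes the proof.
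\end{proof}

\section{A mixed Faber--Krahn inequality on radially aligned cells}\label{sec:FK}

We keep the notation of Section~\ref{sec:ent}. Put
\[
 \mathsf S=|\{u>0\}\cap\Omega_\rho|,\qquad\eta_0=3s-\lambda-\nu .
\]
Since $\eta_0=\min(5s-|\gamma|,\,5+5s-3|\gamma|)$, \eqref{eq:exp} gives $\eta_0>0$.

\begin{proposition}\label{prop:FK}
There is a constant $c_1>0$ such that the following holds for $0<w\le c_1\min(1,\ell)$. In both cases, if $V\mathsf S\le c_1w^3$, then
\begin{equation}\label{eq:FK1}
 \int_{\Omega_{\rho-2\delta}}u^2\lesssim w^{2s}V^\lambda\cA .
\end{equation}
In the tail, if $\mathsf S\le c_1w^3$, then
\begin{equation}\label{eq:FK2}
 \int_{\Omega_{\rho-2\delta}}u^2\lesssim w^{2s}V^\lambda\cA+w^{-(4s-\lambda)/2}\,\mathsf S^s\cN^{1/2}.
\end{equation}
In the tail we also have, for $0<\varepsilon\le\delta$,
\begin{equation}\label{eq:FK3}
 \int_{\Omega_{\rho-3\delta}}u^2\fb\lesssim\varepsilon^{2s}V^{-\eta_0}\cA+\varepsilon^{-2}\int_{\Omega_{\rho-2\delta}}u^2 .
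\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: cells and layers.} In the tail, partition $S^2$ into patches of diameter $\lesssim w/V$ and area $\approx(w/V)^2$. A \emph{cell} is the set of $v$ with $v/|v|$ in a given patch and $|v|\in[jw,(j+1)w)$ for a given integer $j$. Cut each cell into $\lceil V\rceil$ \emph{layers} by dividing its radial interval into equal parts. In the core, where $V\approx1$, take the layers to be the cubes of a grid of side $w$.

Every layer $\Sigma\subset\Omega_\rho$ has volume $\approx w^3/V$ and $\mathsf d$-diameter $\lesssim w$. Let $\bar u$ be the mean of $u$ on each layer. Then
\begin{equation}\label{eq:poin}
 \int_\Sigma(u-\bar u)^2=\frac1{2|\Sigma|}\iint_{\Sigma\times\Sigma}(u(v)-u(y))^2\lesssim w^{2s}V^\lambda\cA(u;\Sigma).
\end{equation}
Call a layer \emph{full} if $u>0$ on more than half of it. Let $\mathcal E$ be the union of $\{u>2\bar u\}$ and of all layers that are not full. On a layer that is not full, Cauchy--Schwarz gives $\int_\Sigma\bar u^2\le\frac12\int_\Sigma u^2$. Where $u>2\bar u$ we have $u\le2(u-\bar u)$. So in every layer
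\begin{equation}\label{eq:bad}
 \int_{\Sigma\cap\mathcal E}u^2\le4\int_\Sigma(u-\bar u)^2 .
\end{equation}
If $V\mathsf S\le c_1w^3$, no layer in $\Omega_\rho$ is full. Summing \eqref{eq:poin} and \eqref{eq:bad} gives \eqref{eq:FK1}.

\emph{Step 2: collisions inside one cell.} Let $\cC$ be a cell that meets $\Omega_{\rho-2\delta}$. Let $\cC^*$ be the union of the cells within distance $\operatorname{diam}\cC$ of $\cC$. For $c_1$ small we have $\cC^*\subset\Omega_{\rho-\delta}$ and $\operatorname{diam}\cC\le\ell$. If $v,v_*\in\cC$, then $v',v_*'\in\cC^*$. Put
\[
 m=\int_\cC u^2,\qquad X=\int_{\cC^*\cap\mathcal E}u^2,\qquad\mathsf S_\cC=|\{u>0\}\cap\cC^*| ,
\]
and let $\cN_\cC$ be the part of $\cN$ with $v\in\cC$. We claim that
\begin{equation}\label{eq:cell}
 m\lesssim X+w^{-\gamma/2}(\mathsf S_\cC/w^3)^s\cN_\cC^{1/2}.
\end{equation}
We may assume $m>0$ and $X\le\varepsilon_0m$, with a small constant $\varepsilon_0\le1/2$ to be chosen. The function $h=u^2\one_{\cC\setminus\mathcal E}$ then has mass between $m/2$ and $m$, and $h\le4\bar u^2$.

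For fixed $v\in\cC$, the set $\{v_*:|v\times v_*|\le\varepsilon_1wV\}$ occupies a fraction $O(\varepsilon_1^2)$ of each layer of $\cC$. Its $h$-mass is therefore $O(\varepsilon_1^2m)$. We fix $\varepsilon_1$ so small that
\[
 \mathcal P=\{(v,v_*)\in\cC^2:|v\times v_*|>\varepsilon_1wV\}
\]
has $h\otimes h$-mass at least $m^2/8$.

Let $\vartheta=A_1\mathsf S_\cC/w^3$, where $A_1$ is a large constant. We take $c_1\le1/A_1$, so that $\vartheta\le1$. Let $\pi$ be the measure on triples $(v,v_*,\sigma')$ obtained from $hh_*\one_{\mathcal P}\dd v\dd v_*$ by choosing $\sigma'$ with uniform probability in the cap $\{\theta\le\vartheta\}$. We estimate two events.

The first event is that $v'$ lies in a full layer. In cylindrical coordinates about the axis $c$, the cap lies in a sector of opening $O(\vartheta|c|/|c\times\sigma|)$. Also
\[
 |v'|^2=|c|^2+\tfrac14r^2+r\,c\cdot\sigma',\qquad r|c\times\sigma|=|v\times v_*| .
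\]
So for $(v,v_*)\in\mathcal P$, the law of $|v'|^2$ has density at most $C/(\vartheta wV)$. There are at most $CV\mathsf S_\cC/w^3$ full layers in $\cC^*$, and on each of them $|v'|^2$ ranges over an interval of length $O(w)$. Hence the first event has $\pi$-measure at most $Cm^2/A_1$.

The second event is that $v'\in\mathcal E$ and $u'>u/2$. On this event $h(v)\le4(u^2\one_{\cC^*\cap\mathcal E})(v')$. By \eqref{eq:change}, its $\pi$-measure is at most
\[
 C\vartheta^{-2}\int h_*\iint_{\theta\le\vartheta}(u^2\one_{\cC^*\cap\mathcal E})(v')\dd v\dd\sigma'\dd v_*\le CmX\le C\varepsilon_0m^2 .
\]

Outside these two events we have $u'\le u/2$. The same estimates hold for $v_*'$. For $A_1$ large and $\varepsilon_0$ small, the set $\{u'\le u/2,\ u_*'\le u_*/2\}$ therefore has $\pi$-measure at least $m^2/16$. On the support of $\pi$ we have $B\gtrsim w^\gamma\vartheta^{-2-2s}$. Thus $\cN_\cC\gtrsim m^2w^\gamma\vartheta^{-2s}$, which proves \eqref{eq:cell}.

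\emph{Step 3: summation.} The sets $\cC^*$ have bounded overlap. Since $2s\ge1$,
\[
 \sum_\cC\mathsf S_\cC^s\cN_\cC^{1/2}\le\Bigl(\sum_\cC\mathsf S_\cC^{2s}\Bigr)^{1/2}\cN^{1/2}\lesssim\mathsf S^s\cN^{1/2}.
\]
Summing \eqref{eq:cell}, and using \eqref{eq:poin}, \eqref{eq:bad} and $6s+\gamma=4s-\lambda$, we obtain \eqref{eq:FK2}.

\emph{Step 4: the potential $\fb$.} Now take $w=\varepsilon V^{-3/2}$, which is allowed for $R$ large. A layer is a union of pieces of spheres, each of area $\approx w^2$. Since $0<|\gamma|-1<2$, the mean of $|v-v_*|^{\gamma+1}$ over $v$ in a layer is at most $Cw^{\gamma+1}\le Cw^{-2}$, for every $v_*$. The mass of $f$ within distance $1$ of $\Omega_4$ is $O(V^{-2})$. So the mean of $\fb$ on a layer is at most $C(1+V^{-3}w^{-2})\le C\varepsilon^{-2}$. Write
\[
 u^2\fb\le2(u-\bar u)^2\fb+2\bar u^2\fb .
\]
For the first term use $\fb\lesssim V^\nu$ and \eqref{eq:poin}. For the second use the bound on the mean. Summing over the layers that meet $\Omega_{\rho-3\delta}$ gives \eqref{eq:FK3}.
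\end{proof}

\section{De Giorgi iteration and proof of Theorem~\ref{thm:main}}\label{sec:DG}

The bounds \eqref{eq:macro} are invariant under forward time translation. It therefore suffices to bound $f(\tau,v_0)$ uniformly in $v_0$. In the tail we take the base level $k=1$ and choose $R$ large. With this $R$ fixed, we choose $k$ large in the core.

\subsection{Nested levels and initial smallness}

For $n\ge0$ put
\[
 k_n=k(2-2^{-n}),\qquad\rho_n=2+2^{-n},\qquad\delta_n=2^{-n-3},\qquad t_n=\tau(1-2^{-n-2}),
\]
and let $t_{-1}=\tau/2$. Then $\rho_{n+1}+2\delta_{n+1}=\rho_n-3\delta_n$. A subscript $n$ marks the objects of Sections~\ref{sec:ent} and~\ref{sec:FK} built from $k_n,\rho_n,\delta_n$. Define
\[
 Y_n=\sup_{t_n\le t\le\tau}\int W_n\psi_n+\int_{t_n}^\tau(\cA_n+\cN_n)\dd t,\qquad
 X_n=\int_{t_n}^\tau\int_{\Omega_{\rho_n-3\delta_n}}u_n^2(k^\beta+\fb).
\]
Proposition~\ref{prop:ent}, multiplied by a cutoff in time, gives
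\begin{equation}\label{eq:energy}
 Y_n\le C^{n+1}\int_{t_{n-1}}^\tau\int_{\Omega_{\rho_n+2\delta_n}}f\varphi_n(k^\beta+\fb).
\end{equation}
On $\{f>k_{n+1}\}$ we have $f\lesssim4^nu_n^2$. Hence $f\varphi_{n+1}\lesssim4^nu_n^2\log K+f^3/K$ for every $K\ge2$. With \eqref{eq:coef}, this yields
\begin{equation}\label{eq:rec}
 Y_{n+1}\le C^{n+1}\bigl(X_n\log K+K^{-1}k^\beta V^7\bigr).
\end{equation}
On $\{f>k_n\}$ we have $\psi_{n-1}\gtrsim4^{-n}k$. Therefore
\begin{equation}\label{eq:meas}
 \mathsf S_n\le C^nY_{n-1}/k\qquad\text{on }[t_n,\tau],\quad n\ge1 .
\end{equation}

In the core, $f\varphi_n\le f^3/k^2$. So \eqref{eq:energy} gives
\[
 Y_0,Y_1\le Y_*:=Ck^{\beta-2},
\]
and we put $n_0=0$.

In the tail, $\int_{\Omega_4}f\lesssim V^{-2}$. Splitting at $f=V^{10}$ in \eqref{eq:energy} gives $Y_0\lesssim1$. Next, \eqref{eq:rec} with $K=V^{10}$ and \eqref{eq:FK3} with $\varepsilon=\delta_n$ give
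\[
 Y_{n+1}\le C_n\log V\,\bigl(V^{-\eta_0}Y_n+V^{-2}\bigr).
\]
Let $n_0=\lceil2/\eta_0\rceil$. Let $\alpha\in(1/2,1)$ be close to $1/2$, depending only on $\gamma$ and $s$ as specified below. For $R$ large,
\[
 Y_{n_0},Y_{n_0+1}\le Y_*:=V^{-1/\alpha}.
\]

In both cases $Y_*$ can be made as small as we wish.

\subsection{The superlinear recurrence and completion of the proof}

Let $a\in(0,1]$ be small, depending only on $\gamma$ and $s$. We prove by induction that
\[
 Y_n\le y_n:=Y_*^{(1+a/8)^{\lfloor(n-n_0)/2\rfloor}},\qquad n\ge n_0 .
\]
Suppose that this holds up to an index $n\ge n_0+1$, and put $Y=y_{n-1}$. Then $Y_{n-1},Y_n\le Y\le Y_*$. For any fixed $C$ and $\epsilon>0$, the quantity $C^{n+1}Y^\epsilon$ tends to zero with $Y_*$, uniformly in $n$. This will ensure the smallness conditions of Proposition~\ref{prop:FK}. We claim that
\begin{equation}\label{eq:claim}
 k^\beta\int_{t_n}^\tau\int_{\Omega_{\rho_n-2\delta_n}}u_n^2\le C^{n+1}Y^{1+a}.
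\end{equation}

\emph{The core.} By \eqref{eq:meas}, we may use \eqref{eq:FK1} with $w=(C^{n+1}Y/k)^{1/3}$. The left side of \eqref{eq:claim} is then at most $C^{n+1}k^{\beta-2s/3}Y^{1+2s/3}$. Since $k^{2-\beta}\lesssim Y^{-1}$, the claim follows once $\beta-2s/3<(2-\beta)\,2s/3$. This holds because $\beta<1$, and $\beta\le4s/3$ by \eqref{eq:exp}.

\emph{The tail, when $\gamma+4s>4s/3$.} This condition means $\lambda<2s/3$. We have $V\le Y^{-\alpha}$, so we may use \eqref{eq:FK1} with $w=(C^{n+1}VY)^{1/3}$. It gives the bound
\[
 C^{n+1}V^{\lambda+2s/3}Y^{1+2s/3}\le C^{n+1}Y^{1+2s/3-\alpha(\lambda+2s/3)}.
\]
The exponent exceeds $1$ for $\alpha$ close to $1/2$.

\emph{The tail, when $\gamma+4s>2\sqrt{s(1-s)}$.} Since $\gamma+4s=2s-\lambda$, this condition gives $\lambda(4s-\lambda)<4s(2s-1)$. So we can fix $\varpi$ with
\[
 \frac\lambda{4s}<\varpi<\frac{2s-1}{4s-\lambda}<\frac13 ,
\]
where the last inequality is equivalent to $\gamma>-3$. Take $w=Y^\varpi$. Then $\mathsf S_n\le c_1w^3$ by \eqref{eq:meas}. Integrating \eqref{eq:FK2} in time gives the bound
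\[
 C^{n+1}\bigl(Y^{1+2s\varpi-\alpha\lambda}+Y^{\frac12+s-\frac12\varpi(4s-\lambda)}\bigr).
\]
Both exponents exceed $1$ for $\alpha$ close to $1/2$. This proves \eqref{eq:claim}.

In the core we have $\fb\lesssim1$. In the tail we apply \eqref{eq:FK3} with $\varepsilon=Y^{a/4}\le\delta_n$. In both cases, \eqref{eq:claim} gives $X_n\le C^{n+1}Y^{1+a/4}$. Also $k^\beta V^7\lesssim Y^{-7}$. Taking $K=Y^{-9}$ in \eqref{eq:rec}, we find that for $Y_*$ small
\[
 Y_{n+1}\le C^{n+1}\bigl(Y^{1+a/4}\log(1/Y)+Y^2\bigr)\le Y^{1+a/8}=y_{n+1}.
\]
This closes the induction.

Thus $Y_n\to0$, which forces $f(\tau,\cdot)\le2k$ on $\Omega_2$, a neighborhood of $v_0$. We conclude that $f(\tau,v_0)\le2$ for $\la{v_0}\ge R$, and that $f(\tau,v_0)\le2k$ for $\la{v_0}\le R$. Both $R$ and $k$ depend only on $B,E,H,\tau$. This proves Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:weak}]
Approximate $f_0$ in $L^1$ by probability densities in $C_c^\infty$ with energy at most $E+1$ and entropy at most $H+1$. Let $f_n$ be the corresponding smooth solutions. For $\phi\in C_c^2$ we have $|\phi'+\phi_*'-\phi-\phi_*|\le C_\phi\min(1,r\theta,r^2\theta)$. The integral of its square against $B\dd\sigma'$ is therefore bounded. By Cauchy--Schwarz,
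\[
 \Bigl|\frac{\dd}{\dd t}\int f_n\phi\Bigr|\le C_\phi D(f_n)^{1/2},
\]
and $\int_0^\infty D(f_n)\dd t\lesssim1$. By the Dunford--Pettis and Ascoli theorems, a subsequence converges weakly in $L^1$ at every time. The limit $f$ is weakly continuous, satisfies $f(0)=f_0$, and inherits the bound of Theorem~\ref{thm:main}.

At each time, $f_n\otimes f_n$ converges weakly in $L^1(\R^6)$ to $f\otimes f$. The kernel in \eqref{eq:weak} is $O(r^{-\lambda})$, so it is bounded away from the diagonal. For $t\ge\tau$, the $L^\infty$ bound makes the contribution of $\{r\le\varepsilon\}$ uniformly $O(\varepsilon^{3-\lambda})$. Hence \eqref{eq:weak} passes to the limit on $(0,\infty)$.
\end{proof}

\section{Thin packets at large velocity and proof of Theorem~\ref{thm:fail}}\label{sec:fail}

Assume the hypothesis of Theorem~\ref{thm:fail}. In particular $\lambda/(2s)>1/3$. For small $\varepsilon>0$ and large $V$, put
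\[
 \kappa=\min\Bigl(\frac\lambda{2s},\frac23\Bigr),\qquad w=V^{-\kappa},\qquad h=V^{2\kappa-2-\varepsilon},\qquad K=V^\varepsilon,\qquad m=Kw^2h=V^{-2}.
\]
Since $1/3<\kappa\le2/3$, for small $\varepsilon$ we have
\begin{equation}\label{eq:scales}
 h\le w,\qquad w^2\le Vh,\qquad V^{-\lambda}\le w^{2s},\qquad V^\gamma\le h^{2s}.
\end{equation}
Fix a probability density $\phi_0\in C_c^\infty(B_1)$. Let $f$ be the smooth solution with datum
\[
 f_0(v)=(1-m)\phi_0(v)+K\phi_0\Bigl(\frac{v_1-V}h,\frac{v_2}w,\frac{v_3}w\Bigr).
\]
Then \eqref{eq:macro} holds with $E$ and $H$ independent of $V$. All constants below are independent of $V$. By the energy bound, the particles of speed $\gtrsim V$ have mass $O(m)$ at all times.

\medskip\noindent\emph{Step 1: an upper barrier.} We use a maximum principle as in \cite{Sil}. Let $N(t)=\max_v\la v^{-\varepsilon}f(t,v)$, so that $N(0)\lesssim1$. By \eqref{eq:change},
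\[
 Q(f,f)(v)=\int f_*r^\gamma\iint b\,\bigl(\cos^{-3-\gamma}\tfrac\theta2\;f(v+z)-f(v)\bigr)\sin\theta\dd\theta\dd e\dd v_*,\qquad z=r\tan\tfrac\theta2\;e .
\]
By Jensen's inequality, the mean of $\la{v+z}^\varepsilon$ in $e$ is at most $\la v^\varepsilon\la z^\varepsilon$. At a point where the maximum is attained, it follows that
\[
 Q(f,f)\lesssim N\la v^\varepsilon\int f_*r^\gamma(1+r^{2s})\dd v_*\lesssim N\la v^\varepsilon\bigl(1+f*|\cdot|^\gamma\bigr).
\]
The mass within distance $1$ of $v$ is $O(\la v^{-2})$. Hence, for small $\varepsilon$,
\[
 f*|\cdot|^\gamma\lesssim1+(N\la v^\varepsilon)^{|\gamma|/3}\la v^{-2(3+\gamma)/3}\lesssim1+N .
\]
Thus $N'\lesssim N(1+N)$ almost everywhere. There is then $t_0\in(0,1]$, independent of $V$, such that on $[0,t_0]$
\begin{equation}\label{eq:barrier}
 f\lesssim\la v^\varepsilon,\qquad f*|\cdot|^{-\lambda}\lesssim1 .
\end{equation}

\medskip\noindent\emph{Step 2: escape from the packet.} Define the continuous function
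\[
 A(t)=\sup_{|v|\le2V}\int_{|v_*|\ge V/2}f_*\,r^{-\lambda}\dd v_* .
\]
Let $\chi$ be a smooth cutoff equal to $1$ on $[-4,4]$ and supported in $[-5,5]$. For $h\le x\le1$, put
\[
 \phi_x=\chi\Bigl(\frac{|v|^2-V^2}{Vx}\Bigr),\qquad\phi^\perp=\chi\Bigl(\frac{|v-Ve_1|}w\Bigr).
\]
Let $\zeta$ be a cutoff at scale $V$, equal to $0$ for $|v|\le V/4$ and to $1$ for $|v|\ge V/2$. All these functions take values in $[0,1]$. By \eqref{eq:scales}, each has integral $m$ against $f_0$. We claim that at any time in $(0,t_0]$ at which $A\le h^{2s}$,
\begin{equation}\label{eq:rates}
 \Bigl|\frac{\dd}{\dd t}\int f\zeta\Bigr|\lesssim mV^{-2s},\qquad
 \Bigl|\frac{\dd}{\dd t}\int f\phi^\perp\Bigr|\lesssim m,\qquad
 \Bigl|\frac{\dd}{\dd t}\int f\phi_x\Bigr|\lesssim m\Bigl(\frac{h^{2s}}{x^{2s}}+V^{-\lambda}\Bigr).
\end{equation}

We use \eqref{eq:weak}. In every pair that contributes, one particle has speed $\gtrsim V$. With \eqref{eq:barrier}, this gives the first bound. For $\phi^\perp$ and $\phi_x$, contributing pairs with $r\le V/4$ have both speeds in $[V/2,2V]$. They give at most $CmAw^{-2s}$ and $CmAx^{-2s}$ respectively. For $\phi^\perp$, pairs with $r>V/4$ give at most $CmV^{-\lambda}w^{-2s}\lesssim m$.

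It remains to treat $\phi_x$ for contributing pairs with $r>V/4$. These have $|c|\lesssim r$. Hence $|v'|^2-|v|^2=r\,c\cdot(\sigma'-\sigma)$ is $O(\theta|v\times v_*|+\theta^2r^2)$, with azimuthal mean $O(\theta^2r^2)$. Apply \eqref{eq:ang} with
\[
 \vartheta^{-1}=\frac{|v\times v_*|}{Vx}+\frac r{\sqrt{Vx}} .
\]
Since $|v\times v_*|\le r\min(|v|,|v_*|)$, we obtain
\[
 r^\gamma|\cB\phi_x|\lesssim r^\gamma\vartheta^{-2s}\lesssim\bigl(V^\gamma x^{-2s}+V^{-\lambda}\bigr)\min(\la v,\la{v_*})^2 .
\]
The faster particle carries mass $O(m)$, and the slower one has bounded energy. Together with \eqref{eq:scales}, this proves \eqref{eq:rates}.

\medskip\noindent\emph{Step 3: the self-interaction stays small.} We show that $A\le h^{2s}$ on $[0,t_0]$ for $\varepsilon$ small and $V$ large. Fix $|v|\le2V$, and let $\mathsf m(\rho)$ be the mass of $f$ in $B_\rho(v)\cap\{|v_*|\ge V/2\}$. Then $\mathsf m(\rho)\lesssim m$, and \eqref{eq:barrier} gives $\mathsf m(\rho)\lesssim K\rho^3$ for $\rho\le1$.

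If $\kappa=2/3$, these two bounds give $A\lesssim KV^{-2+2\lambda/3}$. Here $h^{2s}=V^{-4s/3-2s\varepsilon}$ and $\lambda+2s<3$. So $A=o(h^{2s})$ for small $\varepsilon$.

Now let $\kappa=\lambda/(2s)<2/3$, so that $\lambda<4s/3$. Suppose that $t=0$, or that $A\le h^{2s}$ on $[0,t]$. By \eqref{eq:rates},
\[
 \int f(t)(\zeta-\phi_x)\lesssim m\bigl((h/x)^{2s}+V^{-\lambda}\bigr).
\]
The support of $\phi_x$ meets a ball of radius $\rho$ in a set of volume $O(x\rho^2)$. Therefore, for $\rho\le w$ and $h\le x\le1$,
\[
 \mathsf m(\rho)\lesssim Kx\rho^2+m(h/x)^{2s}+mV^{-\lambda}.
\]
This also holds for $x>1$, because $\mathsf m(\rho)\lesssim K\rho^3$. Choosing $x=h(w/\rho)^{2/(1+2s)}$, we get
\[
 \mathsf m(\rho)\lesssim m(\rho/w)^{\frac{4s}{1+2s}}+\min(K\rho^3,mV^{-\lambda}),\qquad\rho\le w .
\]
We have $\lambda<4s/3<4s/(1+2s)$. Integrating $\mathsf m(\rho)$ against $\rho^{-\lambda-1}\dd\rho$ thus gives
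\[
 A(t)\lesssim mw^{-\lambda}+K(mV^{-\lambda})^{1-\lambda/3}=V^{-2+\lambda^2/2s}+V^{\varepsilon-(2+\lambda)(1-\lambda/3)} .
\]
Here $h^{2s}=V^{2\lambda-4s-2s\varepsilon}$. So for small $\varepsilon$ the right side is $o(h^{2s})$, provided that
\[
 4s<2+2\lambda-\frac{\lambda^2}{2s}\qquad\text{and}\qquad4s<2+\frac{7\lambda}3-\frac{\lambda^2}3 .
\]
The first inequality is $(2s-\lambda)^2<4s(1-s)$. It holds because $0<2s-\lambda=\gamma+4s<2\sqrt{s(1-s)}$. The second inequality follows from the first. Hence $A(t)\le h^{2s}/2$ for large $V$, and continuity gives $A\le h^{2s}$ on $[0,t_0]$.

\medskip\noindent\emph{Step 4: conclusion.} We have $\phi_h\phi^\perp\ge\phi_h+\phi^\perp-\zeta$. By \eqref{eq:rates}, there is $\tau_0\in(0,t_0]$, independent of $V$, such that
\[
 \int f(t)\phi_h\phi^\perp\ge m(1-Ct)\ge m/2,\qquad0\le t\le\tau_0 .
\]
The support of $\phi_h\phi^\perp$ has volume $O(hw^2)$. It follows that $\|f(t)\|_{L^\infty}\gtrsim V^\varepsilon$ on $[0,\tau_0]$. Letting $V\to\infty$ proves Theorem~\ref{thm:fail} for $\tau\le\tau_0$.

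For larger $\tau$, replace $f$ by the solution $\Lambda^{-3}f(\Lambda^\gamma t,v/\Lambda)$, with $\Lambda^{-\gamma}\tau_0=\tau$. This preserves the mass and changes $E$ and $H$ by amounts independent of $V$. The proof is complete.

\end{document}
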